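# The wave kinetic equation for non-quadratic dispersion laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the four-wave kinetic equation, up to a fixed multiple of the kinetic time, from a band-limited cubic equation on a torus of side $L$ and dimension $d\ge5$. The dispersion law is convex and not quadratic; an example is $\sqrt{1+|k|^2}$ on almost every flat torus. The kinetic time is $L^{2+\kappa}$, whereas the resonant sums are ordinary Riemann sums only up to time $L$. The proof rests on a cubic mean value theorem for exponential sums and on a count of lattice points near hypersurfaces.

*Mathematics Subject Classification:* 35Q55, 82C40, 11L07, 11P21.

*Key words:* wave turbulence, exponential sums, quasi-resonances.

## 1. Introduction and statement of the result

We study the mean energies $\mathbb E|a_k(t)|^2$ of the solutions of
$$i\dot a_k=\omega(k)a_k+\frac{\alpha}{L^d}\sum_{k_1-k_2+k_3=k}a_{k_1}\overline{a_{k_2}}a_{k_3},\qquad a_k(0)=\varphi_0(k)^{1/2}\xi_k. \tag{1.1}$$
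All wave numbers run over $\Lambda=\mathcal D\cap L^{-1}\mathbb Z^d$, where $\mathcal D=\{Q\le1\}$ and $Q(k)=k\cdot Ak$ is a positive definite form. The function $\varphi_0\ge0$ is continuous on $\mathcal D$, and the $\xi_k$ are independent standard complex Gaussians. The dispersion law $\omega$ is real and smooth near $\mathcal D$, with positive definite Hessian.

Thus (1.1) is the equation $i\partial_tu=\omega(D)u+\alpha|u|^2u$ on a torus of side $L$, with a frequency cut-off. Its solutions are global because $\sum|a_k|^2$ is conserved.

Let $\alpha=L^{-\gamma}$ and $T=\alpha^{-2}$. The theory of wave turbulence predicts that $\mathbb E|a_k(Tt)|^2$ approaches, as $L\to\infty$, the solution of
$$\partial_t\varphi=\mathcal K(\varphi),\qquad\varphi(0)=\varphi_0, \tag{1.2}$$
where
$$\mathcal K(\varphi)(k)=4\pi\iint(\varphi_1\varphi_2\varphi_3-\varphi\varphi_2\varphi_3+\varphi\varphi_1\varphi_3-\varphi\varphi_1\varphi_2)\,\delta(\Omega)\,dk_1\,dk_2,$$
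$$\Omega=\omega(k)-\omega(k_1)+\omega(k_2)-\omega(k_3).$$
Here $k_3=k-k_1+k_2$, all $k_j$ lie in $\mathcal D$, and $\varphi_j=\varphi(k_j)$. The precise meaning of this integral is given in (4.1).

For the Schrödinger equation the prediction is a theorem. After [3], [4] and [5], Deng and Hani reached the kinetic time for $d\ge3$, without cut-off, first for $\gamma=1$ on generic tori [6] and then for $0<\gamma<1$ [7]. Long kinetic times are treated in [8].

For other dispersion laws, Lukkarinen and Spohn [12] treat equilibrium correlations and Staffilani and Tran [15] a three-wave model, both letting $L\to\infty$ first. Vassilev and Wu [16] treat an oscillator chain below the kinetic time. We know of no derivation at the kinetic time for a non-quadratic law when $T$ is a power of $L$ larger than $L$.

We assume one of the following two conditions.

**(I)** $\omega(k)=W(Q(k))$, where $W$ is smooth, $W''\neq0$ on $[0,1]$, and
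$$|AH\wedge\nu|\gg(|H|\,|\nu|)^{-1/2}\qquad\text{for all }H,\nu\in\mathbb Z^d\setminus\{0\}. \tag{1.3}$$

**(II)** The matrices $D^2\omega(k')-D^2\omega(k)$ and $\partial_zD^2\omega(k)$ have rank at least $3$ whenever $k\ne k'$ lie in $\mathcal D$ and $z\in\mathbb R^d\setminus\{0\}$.

Implied constants, and constants called $C$, may depend on $d,A,\omega,\varphi_0$ and on the number $\kappa$ below.

**Theorem 1.** *Let $d\ge5$, and assume (I) or (II). Let $0<\kappa\le1/100$ and $T=\alpha^{-2}=L^{2+\kappa}$. There is $\tau>0$ such that (1.2) has a unique solution in $C^1([0,\tau];C(\mathcal D))$, and*
$$\lim_{L\to\infty}\ \sup_{0\le t\le\tau}\ \max_{k\in\Lambda}\big|\mathbb E|a_k(Tt)|^2-\varphi(t,k)\big|=0 .$$

The proof occupies sections 2, 3 and 4. We first comment on the statement.

**Examples.** Almost every symmetric matrix $A$ satisfies (1.3). Indeed, within a bounded set, the matrices with $|AH\wedge\nu|\le c(|H||\nu|)^{-1/2}$ have measure $\ll c^{d-1}(|H||\nu|)^{-3(d-1)/2}$, and this is summable over $H$ and $\nu$. After a linear change of variables, (I) therefore covers $\sqrt{1+|k|^2}$, $|k|^2+|k|^4$ and $(1+|k|^2)^s$ ($s>1/2$, $s\ne1$) on almost every flat torus.

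Condition (II) is open and involves no arithmetic. It holds for $|k|^2+P(k)$ for almost every small cubic form $P$, since the symmetric matrices of rank at most $2$ have codimension $(d-1)(d-2)/2>d-1$.

**The scaling law.** Equation (1.2) presupposes that the lattice values of $\Omega$ are equidistributed at scale $1/T$. Deng and Hani [7] single this out as the main obstacle for other dispersion laws: it needs no arithmetic when $\gamma\le1/2$, and is a problem of number theory beyond. Theorem 2 below solves that problem under (I) or (II) for all $\gamma\le1+1/200$.

Theorem 1 itself has $\gamma>1$, a range left open in [6] and [7] even for the Schrödinger equation. For $\omega=|k|^2$ on the square torus equidistribution fails in this range, because $L^2\Omega$ is an integer.

**What is not proved.** We do not treat $d\le4$, nor the equation without cut-off. We do not obtain Theorem 1 for $\gamma\le1$, where one would need cancellations between diagrams such as those of [6] and [7].

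**Outline of proof.** We expand the solution in trees up to order $\log L$ and write its correlations as sums over graphs. Triple edges are removed first, and the remaining graph is dismantled one vertex at a time. This scheme, the special role of ladders, and the treatment of the remainder come from Deng and Hani [6], [7].

Our estimates are of a different kind. An $L^3$ bound for exponential sums with *arbitrary* coefficients disposes of triple edges and ladders with no logarithmic loss. It is an analogue on the torus of the $\ell^3$-dispersivity of [12], and follows from decoupling [2] and the third derivative test. A count of two-wave quasi-resonances then saves a power of $L$ at a fixed proportion of the other vertices.

## 2. Preliminary lemmas

We write $e(x)=e^{2\pi ix}$. In sections 2 and 3, $\|x\|$ is the distance from a real number $x$ to $\mathbb Z$.

### 2.1. Derivative tests

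**Lemma 1.** *Let $f$ be real and smooth on an interval $I$ of length at most $M$, let $0<\lambda\ll1$, and let $\delta>0$.*

*(a) If $|f'''|\asymp\lambda$, then $\sum_{m\in I}e(f(m))\ll M\lambda^{1/6}+\lambda^{-1/3}$.*

*(b) If $|f''|\asymp\lambda$, then $\#\{m\in I:\|f(m)\|\le\delta\}\ll M\delta+M\lambda^{1/3}+\lambda^{-1/2}$.*

Part (a) is [14, Corollary 4.2]; see also [13, Lemma 3]. For (b), Fejér's kernel bounds the count by
$$\ll \frac{M+1}{J}+\frac1J\sum_{1\le j\le J}\Big|\sum_{m\in I}e(jf(m))\Big|\qquad(1\le J\ll1/\delta). \tag{2.1}$$
Apply the second derivative test [9, Theorem 2.2] with $J\asymp\min(\delta^{-1},\lambda^{-1/3})$. ∎

### 2.2. Lattice points near a hypersurface

**Lemma 2.** *Let $F$ be smooth on a ball of radius $\asymp1$ centred at $k_0$, with $|\nabla F|\asymp1$. Suppose that its derivatives of orders $2$ and $3$ are $O(\mu)$, where $0<\mu\ll1$, and that the restriction of $D^2F(k_0)$ to $\nabla F(k_0)^\perp$ has norm $\gg\mu$. Let $0<\delta\le1$. In some concentric ball of radius $\gg1$, the number of $k\in L^{-1}\mathbb Z^d$ with $F(k)=F(k_0)+O(\delta/L)$ is*
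$$\ll L^{d-1}\big(\delta+L^{-1/3}+(\mu L)^{-1/2}\big).$$

*Proof.* After permuting the coordinates, the level set through $k_0$ is the graph of a function $f$ of the last $d-1$ of them. Implicit differentiation gives $|D^2f|\asymp\mu$ at the centre and $D^3f\ll\mu$. So $|\partial_z^2f|\asymp\mu$ on a small ball, for some $z$ which is a basis vector or a sum of two. Apply Lemma 1(b), with $\lambda=\mu/L$, to $Lf(\cdot/L)$ on each of $O(L^{d-2})$ lattice lines of direction $z$. ∎

### 2.3. Bourgain and Demeter's inequality

For $f:\Lambda\to\mathbb C$, $x\in\mathbb R^d/L\mathbb Z^d$ and $y\in\mathbb R$, put
$$u_f(x,y)=L^{-d}\sum_kf(k)e(k\cdot x)e^{-iy\omega(k)},\qquad\|f\|_2^2=L^{-d}\sum_k|f(k)|^2 .$$
Integrals in $x$ are taken over the torus, with Lebesgue measure.

**Lemma 3.** *With $p_0=2+4/d$, we have*
$$\int_{-T}^T\int|u_f|^{p_0}\,dx\,dy\ll_\varepsilon L^{\kappa+\varepsilon}\|f\|_2^{p_0}.$$

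*Proof.* By [2, Theorem 2.2], a sum $\sum c_\zeta e(\zeta\cdot X)$ over a $1/L$-separated subset of a compact hypersurface of $\mathbb R^{d+1}$ with definite second fundamental form has $L^{p_0}$ mean $\ll_\varepsilon L^\varepsilon(\sum|c_\zeta|^2)^{1/2}$ on every ball of radius $\gg L^2$. Take a ball of radius $2T$, use periodicity in $x$, and note that $L^dT\cdot L^{-dp_0/2}=L^\kappa$. ∎

### 2.4. Dismantling a graph

A *diagram* of order $n$ is a connected oriented multigraph with $n$ vertices and two external *legs*, one incoming and one outgoing. Every vertex has two incoming and two outgoing ends, legs included. The diagram of order $0$ is a single line. A diagram is *reduced* if it has no loop and no triple edge.

To *clean* a graph is to delete all its bridges and then its isolated vertices. Take a reduced diagram of order $m\ge1$, delete its legs and clean it. Then repeat the following step until nothing is left: delete a vertex $v$ of minimal degree, with its edges, and clean. We speak of a *$j$-step* if $v$ has degree $j$.

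A 3-step is a *rung* if it deletes exactly two vertices $v,w$, a double edge joining them, and two further edges $vv'$ and $ww'$. After a rung we choose $v'$ whenever it has minimal degree. We fix one such dismantling for each diagram.

**Lemma 4.** *There are only 2-steps and 3-steps. Their numbers $g_2,g_3$ satisfy $m=g_2+2g_3$. The last step is a 2-step, and at most $7g_2$ of the 3-steps are not rungs.*

*Proof.* After cleaning, each component is bridgeless. It has a vertex of degree at most $3$, because the diagram is connected and has legs.

Let $v$ have degree $j\in\{2,3\}$ in the component $\mathcal C$. Each component of $\mathcal C-v$ receives at least two edges from $v$, so $\mathcal C-v$ is connected. The step therefore lowers the cycle rank by $j-1$. This rank is initially $m$, whence $m=g_2+2g_3$.

The bridges of $\mathcal C-v$ cut it into $p$ pieces, say. Call a piece a *block* if it is not a single vertex. The deleted edges have $2(p-1)+j$ ends in the pieces, and at least two in each. Thus each piece has exactly two, except that one piece has three when $j=3$. It follows that:

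- a 2-step isolates only vertices of degree $2$;
- a 3-step isolates at most one vertex;
- a 3-step which isolates a vertex leaves at least one block, as there is no triple edge, and is a rung if it leaves exactly one.

In the initial cleaning each piece also has two deleted ends, since by parity every bridge separates the legs. So no vertex is isolated at that stage.

Let $F_0$ be the initial number of blocks, and let a step leave $F$ blocks in place of $\mathcal C$. Then $F_0+\sum(F-1)=0$, and $F=0$ occurs only in 2-steps. In particular the last step is a 2-step, and
$$F_0+\sum(F-1)_+\le g_2. \tag{2.2}$$

A step creates at most $3F$ vertices of degree $2$, and if it creates one it is followed by a 2-step. By (2.2), at most $6g_2$ vertices of degree $2$ ever appear. Hence the number $I$ of vertices isolated in 2-steps is at most $6g_2$.

If $I'$ of the 3-steps isolate no vertex, counting vertices gives $m=g_2+I+2g_3-I'$, so $I'=I$. Every other 3-step which is not a rung has $F\ge2$, and by (2.2) there are at most $g_2$ of these. ∎

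## 3. The Diophantine problem

### 3.1. Statement of the result

For a triple $\mathbf f=(f_1,f_2,f_3)$ of functions on $\Lambda$, put
$$S_L(\mathbf f;k,y)=L^{-2d}\sum_{k_1-k_2+k_3=k}f_1(k_1)f_2(k_2)f_3(k_3)e^{iy\Omega}.$$
When the $f_j$ are continuous on $\mathcal D$, let $S(\mathbf f;k,y)$ be the corresponding integral in $dk_1\,dk_2$. It is continuous in $(k,y)$.

**Theorem 2.** *Assume the hypotheses of Theorem 1.*

*(i) We have $\int_{-T}^T\max_k|S_L(\mathbf f;k,y)|\,dy\ll\prod\|f_j\|_\infty$.*

*(ii) For continuous $f_j$, we have $\int_{\mathbb R}\max_k|S(\mathbf f;k,y)|\,dy\ll\prod\|f_j\|_\infty$, and*
$$\int_{-T}^T\max_{k\in\Lambda}|S_L-S|\,dy\to0\qquad(L\to\infty).$$

*(iii) Uniformly in $k\in\Lambda$ and $\sigma\in\mathbb R$, the system*
$$k_1-k_2+k_3=k,\qquad|\Omega-\sigma|\le1/T$$
*has $O(L^{2d}/T)$ solutions in $\Lambda^3$.*

*(iv) Uniformly in $h\in L^{-1}\mathbb Z^d$ and $\sigma\in\mathbb R$, the system*
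$$k'\pm k=h,\qquad|\omega(k')\pm\omega(k)-\sigma|\le1/T$$
*has $O(L^{d-1-\kappa})$ solutions in $\Lambda^2$, provided that $h\ne0$ when the sign is minus.*

### 3.2. Reduction to a mean value

The first three assertions follow from the next lemma.

**Lemma 5.** *We have $\int_{-T}^T\int|u_f|^3\,dx\,dy\ll\|f\|_2^3$. For fixed $f\in C(\mathcal D)$,*
$$\lim_{R\to\infty}\limsup_{L\to\infty}\int_{R\le|y|\le T}\int|u_f|^3\,dx\,dy=0. \tag{3.1}$$

Indeed,
$$S_L=e^{iy\omega(k)}\int u_{f_1}\,\overline{u_{\bar f_2}}\,u_{f_3}\,e(-k\cdot x)\,dx,$$
so Hölder's inequality gives (i).

For bounded $y$, the Riemann sums $S_L$ tend to $S$ uniformly. The bound in (ii) then follows from (i), and the convergence follows from (3.1) and Hölder's inequality.

By Fejér's kernel, the count in (iii) is $\ll L^{2d}T^{-1}\int_{-T}^T|S_L(1,1,1;k,y)|\,dy$.

### 3.3. Proof of Lemma 5

The hypotheses on $\omega$ persist on a slightly larger ellipsoid $\mathcal D^+$. Let $\chi$ be smooth and supported inside $\mathcal D^+$, and define $u_\chi$ by summing over all of $L^{-1}\mathbb Z^d$.

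a) We first show that
$$u_\chi\ll(1+|y|)^{-d/2}\quad(|y|\le L),\qquad u_\chi\ll L^{-1/7}\quad(L\le|y|\le2T). \tag{3.2}$$
For the first bound, apply Poisson summation. Stationary phase bounds $O(1)$ of the terms by $(1+|y|)^{-d/2}$. The others have no stationary point and contribute $O(L^{-2d})$.

For the second bound, suppose that (I) holds. Then
$$\partial_z^3\omega(k)=12W''\,Q(z)(Ak\cdot z)+8W'''\,(Ak\cdot z)^3 .$$
Taking $z$ at a small fixed angle to $(Ak)^\perp$ shows that this cubic form in $z$ has norm $\asymp|k|$.

The terms with $|k|\ll L^{-1/30}$ contribute $O(L^{-1/6})$. Cover the rest by $O(\log L)$ disjoint cubes, on each of which $|k|\asymp r$ and whose side is a small multiple of $r$. On each cube $|\partial_z^3\omega|\asymp r$ for some bounded integer vector $z$.

Along lattice lines of direction $z$, use partial summation and Lemma 1(a) with $\lambda=|y|r/L^3$. Since $L^{-61/30}\ll\lambda\ll L^{-1+\kappa}$, each line contributes $O(L^{1-(1-\kappa)/6})$. There are $O(L^{d-1})$ lines in each cube, and (3.2) follows.

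Under (II) the cubic form has norm $\asymp1$, and the same argument applies with $O(1)$ cubes and $\lambda=|y|/L^3$.

b) We now use the level set argument of Bourgain [1]. Let $\|f\|_2=1$, so that $u_f\ll1$. Take $\chi\ge0$ equal to $1$ on $\mathcal D$. Put
$$E=\{(x,y):|y|\le T,\ |u_f|>\lambda\},\qquad\psi=1_Eu_f/|u_f|.$$
Cauchy's inequality in $k$ gives $\lambda^2|E|^2\le\langle u_\chi*\psi,\psi\rangle$.

Take $p=29/10$, so that $p_0<p<3$. Convolution in $x$ with $u_\chi(\cdot,y)$ is bounded on $L^2$. By interpolation with (3.2), for $|y|\le L$ it maps $L^{p'}$ to $L^p$ with norm $\ll(1+|y|)^{-d(1/2-1/p)}$. This function of $y$ belongs to $L^{p/2}$, because $p>p_0$. Young's inequality and (3.2) give
$$\lambda^2|E|^2\ll|E|^{2/p'}+L^{-1/7}|E|^2 .$$
Hence $|E|\ll\lambda^{-p}$ for $\lambda\ge CL^{-1/14}$, and these levels contribute $O(1)$ to $\iint|u_f|^3$. As $3-p_0\ge1/5$, Lemma 3 bounds the contribution of the lower levels by $O(L^{-1/70+\kappa+\varepsilon})=o(1)$. This proves the first assertion.

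c) By that assertion and density in $L^2(\mathcal D)$, it suffices to prove (3.1) for a smooth $f$ supported inside $\mathcal D$. By (3.2) and Parseval's identity, the range $R\le|y|\le L$ contributes $O(R^{1-d/2})$. By (3.2) and Lemma 3, the range $|y|>L$ contributes $O(L^{-1/35+\kappa+\varepsilon})$. ∎

### 3.4. Proof of (iv)

Put $\eta=L^{-\kappa}=L^2/T$ and $k=m/L$.

a) Suppose that the sign is plus. The function $G(m)=L^2(\omega(m/L)+\omega(h-m/L))$ has Hessian $\gg1$ on a convex domain, and it varies by at most $2\eta$ on the solutions. If a solution $m$ were a convex combination $\sum\lambda_im_i$ of other solutions, we should have
$$\sum\lambda_iG(m_i)-G(m)\gg\sum\lambda_i|m_i-m|^2\ge1,$$
which is false for large $L$. So the solutions in each plane parallel to the first two axes are the vertices of a convex polygon of perimeter $O(L)$. By Jarník's theorem [11] there are $O(L^{2/3})$ of them, and the total is $O(L^{d-4/3})$.

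b) Now let the sign be minus, and write $h=H/L$. We may assume that there is a solution, so that $\sigma\ll|h|\ll1$. It suffices to count in a ball of small fixed radius centred at a solution. By convexity,
$$|\nabla\omega(k+h)-\nabla\omega(k)|\asymp|h|. \tag{3.3}$$

Under (II), take $F(k)=(\omega(k+h)-\omega(k))/|h|$. A form of rank at least $3$ does not vanish on a hyperplane. By compactness, the limit $h\to0$ included, Lemma 2 applies with $\mu=1$ and $\delta=\eta$, and gives (iv).

c) Under (I), convexity gives $W'>0$. Put
$$\Psi(q)=W^{-1}(W(q)+\sigma)-q,\qquad F(k)=\frac{2Ah\cdot k+Q(h)-\Psi(Q(k))}{|h|}.$$
Then $\omega(k+h)-\omega(k)-\sigma$ is the product of $|h|F$ and a smooth function of size $\asymp1$ with bounded derivatives. Thus $F\ll\eta/L$ at the solutions, and (3.3) gives $|\nabla F|\asymp1$ on our ball.

The function $\Psi$ and its derivatives are $O(|\sigma|)$. Since $W''\ne0$,
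$$|\Psi'(q)|=\Big|\frac{W'(q)}{W'(q+\Psi(q))}-1\Big|\asymp|\sigma|.$$
Hence $D^2F$ is definite, of size $\mu=|\sigma|/|h|$, on $(Ak)^\perp$. Its restriction to any hyperplane therefore has norm $\asymp\mu$. Lemma 2 gives (iv) if $\mu\ge L^{-1+2\kappa}$.

d) It remains to treat $\mu<L^{-1+2\kappa}$. Put $\beta=AH$ and $\Sigma=L^2|\sigma|\ll|\beta|L^{2\kappa}$. The solutions satisfy
$$G(m):=2\beta\cdot m+Q(H)-R(m)\ll\eta,$$
where $R(m)=L^2\Psi(Q(m/L))\ll\Sigma$ and $\nabla R\ll\Sigma/L$. Let $\beta_1$ be the largest coordinate of $\beta$ in absolute value.

The solutions lie within $O(L^{2\kappa})$ of a hyperplane, hence in $O((L/M)^{d-1})$ cubes of side $M=L^{1-3\kappa}$. On the solutions in one cube, $\beta\cdot m/\beta_1$ is constant up to $O(\eta)$. By the analogue of (2.1) in $d-1$ variables, their number is
$$\ll\eta M^{d-1}+\eta M^{d-2}\sum_{j\le1/\eta}\Big(\max_i\|j\beta_i/\beta_1\|\Big)^{-1}.$$
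This proves (iv), unless there are an integer $1\le j\le L^\kappa$ and a vector $\nu\in\mathbb Z^d$ with
$$\nu=j\beta/\beta_1+O(L^{-1+4\kappa}).$$

In that case $\nu\cdot m$ takes $O(L^{4\kappa})$ values on the solutions. Put $z_i=\nu_1\mathbf e_i-\nu_i\mathbf e_1$ for $2\le i\le d$. The vectors $z_i/j$ form a basis of $\nu^\perp$ with bounded condition number. If $z$ is one of the $z_i$ or a sum of two of them, the solutions lie on $O(L^{d-2+5\kappa})$ progressions of difference $z$.

If $\Sigma\ge L^{1/4}$, then by c) we can choose $z$ so that $|\partial_z^2G|\gg\Sigma/L^2$ on our ball. Each progression then contains $O(L^{7/8})$ solutions.

If $\Sigma<L^{1/4}$, then by (1.3) some $z=z_i$ satisfies
$$|\beta\cdot z|\gg|\beta\wedge\nu|\gg L^{-1/2-\kappa},$$
while $\partial_zR\ll L^{-3/4+\kappa}$. Each progression then contains $O(L^{1/2+\kappa})$ solutions.

In both cases the total is $\ll L^{d-9/8+5\kappa}\ll L^{d-1-\kappa}$. Theorem 2 is proved. ∎

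## 4. Proof of Theorem 1

No constant below depends on $\tau\le1$, and $L$ is large in terms of $\tau$.

**Step 0: normalizations**

Writing $2\pi\delta(\Omega)=\int e^{iy\Omega}dy$, we define
$$\mathcal K(\varphi)=2\int_{\mathbb R}\big(S(\varphi,\varphi,\varphi)-\varphi S(1,\varphi,\varphi)+\varphi S(\varphi,1,\varphi)-\varphi S(\varphi,\varphi,1)\big)\,dy. \tag{4.1}$$
By Theorem 2(ii), this is a bounded cubic map on $C(\mathcal D)$. For small $\tau$, equation (1.2) therefore has a unique solution on $[0,\tau]$, and it is the sum of its Taylor series at $0$.

Put
$$b_k(t)=a_k(Tt)\exp\Big(iTt\Big(\omega(k)+2\alpha L^{-d}\sum_{k'}|a_{k'}|^2\Big)\Big),\qquad\rho=T^{1/2}L^{-d}.$$
Then (1.1) becomes $b=b^{(0)}+\mathcal I(b,b,b)$, where $b^{(0)}=a(0)$ and
$$\mathcal I(x,x',x'')_k(t)=-i\rho\int_0^t\sum_{k_1-k_2+k_3=k}\epsilon\,x_{k_1}\overline{x'_{k_2}}x''_{k_3}e^{iTs\Omega}\,ds,\qquad\epsilon=1-1_{k_1=k}-1_{k_3=k}.$$

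**Step 1: trees and diagrams**

Define
$$b^{(n)}=\sum_{n_1+n_2+n_3=n-1}\mathcal I(b^{(n_1)},b^{(n_2)},b^{(n_3)}).$$
This is a sum over at most $C^n$ ternary trees with $n$ internal vertices. Orient an edge towards the root if it carries an unconjugated factor, and away from the root otherwise.

By Wick's formula, $\mathbb E\,b_k^{(n')}\overline{b_k^{(n'')}}$ is a sum over *couples*. A couple consists of a tree, a conjugate tree, and a pairing of the unconjugated leaves with the conjugated ones. Gluing paired leaves gives a diagram of order $n=n'+n''$. It is connected because each tree has an odd number of leaves. A diagram comes from at most $24^n$ couples, since a couple is recovered by naming the parent end and the three child ends at each vertex.

A *decoration* of a diagram $\mathcal G$ assigns a momentum $k_e\in\Lambda$ to each edge, and $k$ to the legs, with equal incoming and outgoing sums at every vertex. Let $\Omega_v$ be the sum of $\omega(k_e)$ over the outgoing ends at $v$, minus the sum over the incoming ends. Let $\epsilon_v$ be the value of $\epsilon$ at $v$; it is unchanged when the orientations are reversed.

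Define $\|\mathcal G\|$ as the supremum of
$$\Big|\rho^n\sum_{\text{decorations}}\prod_ef_e(k_e)\prod_v\epsilon_v\int_{\mathcal P}\prod_ve^{iTt_v\Omega_v}\,dt_v\Big| \tag{4.2}$$
over $k$, over weights $|f_e|\le1$ on edges and legs, and over sets $\mathcal P$ of the following form: a product of subintervals of $[0,\tau]$, cut by inequalities $t_u<t_v$ between some adjacent vertices. The contribution of a couple is $\ll C^n\|\mathcal G\|$.

**Step 2: loops and triple edges**

If $v$ carries a loop, its two other ends have the same momentum. Moreover $\epsilon_v=0$ unless the loop has this momentum too. Delete $v$ and merge these two ends, to get a diagram $\mathcal G'$. Fixing $t_v$ in (4.2) shows that $\|\mathcal G\|\le\tau\rho\|\mathcal G'\|$.

If $v,w$ are joined by a triple edge, their two other ends have the same momentum $k'$, and $\Omega_w=-\Omega_v$, $\epsilon_w=\epsilon_v$. Delete $v,w$ and merge these ends, to get $\mathcal G'$. For fixed $t_v,t_w$, what remains is an expression (4.2) for $\mathcal G'$, in which the merged edge has the extra weight
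$$T\,\widetilde S_L\big(\mathbf f;k',\pm T(t_v-t_w)\big).$$
Here $\widetilde S_L$ is $S_L$ with the factor $\epsilon^2$ inserted, so that $\widetilde S_L-S_L\ll L^{-d}\prod\|f_j\|_\infty$. By Theorem 2(i),
$$\int_0^\tau\!\!\int_0^\tau T\max_{k'}\big|\widetilde S_L(\mathbf f;k',\pm T(t_v-t_w))\big|\,dt_v\,dt_w\le C\tau\prod\|f_j\|_\infty . \tag{4.3}$$
Hence $\|\mathcal G\|\le C\tau\|\mathcal G'\|$.

We call a diagram, or a couple, *regular* if removals of triple edges alone bring it to order $0$.

**Step 3: reduced diagrams**

We claim that, for $1\le m\le(\log L)^3$,
$$\sum_{\mathcal G\text{ reduced of order }m}\|\mathcal G\|\le(C\tau)^{m/2}L^{-\kappa/4}. \tag{4.4}$$

Dismantle $\mathcal G$ as in §2.4. At a rung, $v$ and $w$ each have one end which was deleted earlier. Call the rung *flat*, for a given decoration, if these two ends have opposite orientations and equal momenta. The edges $vv'$ and $ww'$ then have the same property, and $\Omega_w=-\Omega_v$.

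Split the sum (4.2) according to the set $\mathcal F$ of flat rungs. A flat rung is *pinned* if the next step is a flat rung whose pair of vertices is not $\{v',w'\}$; otherwise it is *idle*. A *ladder* is a maximal run of consecutive idle rungs.

Let $g\ge1$ be the number of 2-steps plus the number of rungs which are not idle. By Lemma 4, at most $8g$ steps are not idle rungs. So there are at most $8g$ ladders, and at most $16g$ vertices lie outside them.

*Separating the times.* Only $O(g)$ of the inequalities $t_u<t_v$ concern vertices which are not in a common ladder. Each of these is given by a $2$-periodic step function of $t_v-t_u$. Replace it by its Fejér mean of order $M=[\exp((\log L)^5)]$. This changes (4.2) by at most $L^{Cm}M^{-1/2}$, which is negligible in (4.5) below.

Expand these means in Fourier series, at a total cost $(C\log M)^{O(g)}$. The time integral is now a product of one integral for each ladder and one for each other vertex. The latter is
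$$\ll(1+|T\Omega_v-\sigma_v|)^{-1},$$
with $\sigma_v$ independent of the decoration. At the cost of a factor $O(\log L)$, it confines $\Omega_v$ to an interval of length $1/T$.

*Summing the momenta.* We sum from the last step back to the first. At each step, the momenta of the edges deleted earlier are fixed. The momenta of bridges are determined by conservation. As $m=g_2+2g_3$, we may allot $\rho$ to each 2-step and $\rho^2$ to each 3-step. Up to $O(\log^2L)$, the steps outside ladders give the following factors.

- A 2-step gives $\rho L^{d-1-\kappa}=L^{-\kappa/2}$, by Theorem 2(iv). In the excluded case $h=0$, the factor $\epsilon_v$ leaves only one term.
- A 3-step which is not a rung gives $\rho^2L^{2d}/T=1$, by Theorem 2(iii).
- A rung which is not flat gives $L^{-\kappa}$. Indeed, $\Omega_v+\Omega_w$ does not involve the double edge, so Theorem 2(iv) applies to $vv'$ and $ww'$; the excluded case is the flat one. The double edge is then counted as in a 2-step.
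- A pinned rung gives $\rho L^{-\kappa/2}$. Indeed, the next rung consists of $v'$ and a vertex other than $w'$, whose missing end was deleted before the present step. Its flatness fixes the momentum of $vv'$, and only the double edge remains to be counted.

Now consider a ladder with $r$ rungs. The later steps produce a function $\Phi_r$ of the common momentum of its last two edges, and $\Phi_r$ does not depend on the times of the ladder. Fix these times.

Summation over the $i$-th rung turns $\Phi_i$ into a function
$$\Phi_{i-1}=T\,\widetilde S_L\big(\mathbf f;\cdot,\pm T(t_{v_i}-t_{w_i})\big),$$
where one member of $\mathbf f$ is bounded by $|\Phi_i|$ and the other two by $1$. The triple $\mathbf f$ depends only on the times of the rungs $i+1,\dots,r$. Integrating over the times of the rungs $1,2,\dots,r$ in this order, and using (4.3), we find that the ladder gives a factor $(C\tau)^r$.

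Altogether, the part of (4.2) attached to $\mathcal F$ is at most
$$(C\tau)^{m/2}\,\tau^{-8g}(\log L)^{Cg}L^{-\kappa g/2}\le(C\tau)^{m/2}L^{-\kappa g/3}. \tag{4.5}$$

A pair $(\mathcal G,\mathcal F)$ with given $m$ and $g$ is specified by the lengths and orientations of its ladders, a matching of $O(g)$ ends, and a subset of the steps. There are at most $C^m(Cm)^{Cg}$ such pairs. Summing (4.5) over them, and over $g\ge1$, gives (4.4).

Every diagram of order $n$ arises from a reduced one, possibly of order $0$, by reversing the operations of Step 2. Each reversal replaces an edge by three or five edges, so the process is encoded by a plane forest of size $O(n)$. There are at most $C^n$ such forests. Hence, for $n\le(\log L)^3$,
$$\sum_{\text{order }n}\|\mathcal G\|\le(C\tau)^{n/2},\qquad\sum_{\substack{\text{order }n\\ \text{not regular}}}\|\mathcal G\|\le(C\tau)^{n/2}L^{-\kappa/4}. \tag{4.6}$$

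**Step 4: the remainder**

Let $N=[\log L]$ and $B=\sum_{n\le N}b^{(n)}$. The difference $r=b-B$ satisfies
$$r=\mathcal E+\mathcal Lr+\mathcal Q(r),$$
where
$$\mathcal E=\sum_{\substack{n_1,n_2,n_3\le N\\ n_1+n_2+n_3\ge N}}\mathcal I(b^{(n_1)},b^{(n_2)},b^{(n_3)}),\qquad\mathcal Lx=\mathcal I(x,B,B)+\mathcal I(B,x,B)+\mathcal I(B,B,x),$$
and $\mathcal Q$ collects the terms of degrees $2$ and $3$ in $r$.

We use the supremum norm on $\Lambda\times[0,\tau]$. The trilinear maps $\mathcal I$ and $\partial_t\mathcal I$ have norm at most $L^{2d}$. We write $\theta=(C\tau)^{1/2}\le1/2$ with $C$ large, and $\Gamma$ for exponents which depend only on $d$.

A polynomial of degree $l$ in Gaussian variables has $L^4$ norm at most $3^{l/2}$ times its $L^2$ norm [10, Chapter 5]. So (4.6) gives
$$\big(\mathbb E|b^{(n)}_k(t)|^4\big)^{1/4}\ll\theta^n\qquad(n\le N). \tag{4.7}$$

Let $z_k(t)=\zeta1_{k=k'}1_{t>s}$, with $\zeta\in\{1,i\}$, and let $1\le j\le N$. Then $\mathcal L^jz$ is a sum over trees with one marked leaf and $n$ internal vertices, where $j\le n\le j(2N+1)$. There are at most $C^n$ terms for each $n$.

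In the mean square of one term, glue the two marked leaves. This produces an edge of weight $1_{k_e=k'}$ and two conditions $t_v>s$, which are allowed in (4.2). By (4.6) and the triangle inequality,
$$\big(\mathbb E|(\mathcal L^jz)_k(t)|^2\big)^{1/2}\ll\theta^j. \tag{4.8}$$

Now use $\|x\|\le\sum_k(|x_k(0)|+\int_0^\tau|\dot x_k|\,dt)$, Hölder's inequality, (4.7) and (4.8). We get
$$\mathbb E\|B\|\le L^\Gamma,\qquad\mathbb E\|\mathcal E\|\le L^\Gamma\theta^N,\qquad\mathbb E\|\mathcal L^jz\|\le L^\Gamma\theta^j .$$
As $\mathcal Lx$ is the integral of its derivative, it is a real superposition of the functions $z$. Therefore
$$\|\mathcal L^j\|\le3L^{2d}\|B\|^2\sum_{k',\zeta}\int_0^\tau\|\mathcal L^{j-1}z\|\,ds .$$
By Markov's inequality there is $\Gamma>2d$ such that, outside an event of probability at most $L^{-4d}$,
$$\|B\|\le L^\Gamma,\qquad\|\mathcal E\|\le L^\Gamma\theta^N,\qquad\|\mathcal L^j\|\le L^\Gamma\theta^j\quad(j\le N).$$

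Fix $\tau$ so small that $\theta\le e^{-11\Gamma}$, and hence $\theta^N\le L^{-10\Gamma}$. Outside the exceptional event, the operator
$$(1-\mathcal L)^{-1}=(1-\mathcal L^N)^{-1}\sum_{j<N}\mathcal L^j$$
has norm at most $4L^\Gamma$. The map $r\mapsto(1-\mathcal L)^{-1}(\mathcal E+\mathcal Q(r))$ is then a contraction of the ball $\|r\|\le L^{-5\Gamma}$. By uniqueness for (1.1), $\|b-B\|\le L^{-5\Gamma}$.

On the exceptional event we use $|b_k|^2\le\sum\varphi_0(k')|\xi_{k'}|^2$, together with (4.7) and Cauchy's inequality. We conclude that, uniformly in $k$ and $t$,
$$\mathbb E|b_k(t)|^2=\mathbb E|B_k(t)|^2+O(L^{-d}). \tag{4.9}$$

**Step 5: the regular couples**

By (4.6), the couples which are not regular contribute $O(L^{-\kappa/4})$ to $\mathbb E|B_k(t)|^2$, and the regular couples of order $2j$ contribute $O(\theta^{2j})$. It remains to show that, for fixed $j$, the sum of the latter tends to $t^j\partial_t^j\varphi(0,k)/j!$, uniformly in $k$ and $t$.

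Distinct triple edges have no common vertex, so their removals commute. The vertices of a regular couple are thus matched in well-defined pairs $\{v_i,w_i\}$. Take the variables $s_i=t_{v_i}$ and $y_i=T(t_{v_i}-t_{w_i})$.

Up to a constant of modulus one, the couple contributes $\int1_{\mathcal P}\,\Phi_L(k,y)\,ds\,dy$. Here $\Phi_L$ is built from $\varphi_0$ and $1$ by products and by $j$ applications of $\widetilde S_L$, each with its own variable $\pm y_i$. Let $\Phi$ be built in the same way from $S$. By Theorem 2(i) and (ii), dominated convergence and induction on $j$,
$$\int_{\mathbb R^j}\max_k|\Phi|\,dy<\infty,\qquad\int_{[-T,T]^j}\max_{k\in\Lambda}|\Phi_L-\Phi|\,dy\to0 .$$

For almost every $y$, the function $1_{\mathcal P}$ converges in $L^1(ds)$, uniformly in $t$. The limiting conditions are these: $s\in[0,t]^j$; the $s_i$ respect the parent relations between different pairs; and $y_i$ has a prescribed sign if one of $v_i,w_i$ is the parent of the other.

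Splitting according to the order of the $s_i$, we see that the sum of the limits is $t^jP_j(\varphi_0)/j!$. Here $P_j$ is a sum, over regular couples with a compatible ordering of their pairs, of bounded multilinear expressions in the weights of the pairs of leaves.

We have $P_0(\varphi_0)=\varphi_0$. There are fourteen regular couples of order $2$.

- In two of them each tree has one internal vertex. They give the first term of (4.1).
- In six, both vertices belong to the first tree. The lower vertex is the first, second or third child of the upper one, with sign $-$, $+$ or $-$ and two pairings in each case. They give the part $y>0$ of the other three terms of (4.1).
- The six conjugate couples give the part $y<0$.

Thus $P_1=\mathcal K$.

For general $j$, consider the earliest pair $\{v,w\}$. It has no internal descendant outside itself. Any vertex which has to be removed to create the triple edge between $v$ and $w$ is separated from the legs by $v,w$, and would be such a descendant. So $v,w$ are already joined by a triple edge, and their other children are leaves.

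It follows that the ordered couple arises, in exactly one way, from an ordered regular couple of order $2j-2$, by substituting a regular couple of order $2$ for a pair of leaves. Conversely, every such substitution is allowed. The sum of the fourteen substitutions replaces the weight $\varphi_0$ of that pair of leaves by $\mathcal K(\varphi_0)$. Hence
$$P_j(\varphi_0)=dP_{j-1}(\varphi_0)\,[\mathcal K(\varphi_0)].$$
This is the recursion satisfied by $\partial_t^j\varphi(0)$. Together with (4.9), it proves Theorem 1. ∎
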